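# The integrability threshold for regularity of steady Navier–Stokes flows, and singular solutions in dimensions eight and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that weak solutions of the stationary Navier–Stokes equations with finite Dirichlet energy can be singular in every dimension $n\ge8$, even with zero force and with the local energy equality. For $n\ge9$, the threshold exponent $q$ at which $u\in L^q$ forces interior regularity is $(n-1)/2$. With a smooth force and $n\geq 8$, the singular set can have positive Lebesgue measure. In dimension seven this cannot happen: the singular set of a suitable weak solution has zero three-dimensional Hausdorff measure.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open and $f\in L^\infty_{loc}(\Omega)$. A *weak solution* is a pair $u\in H^1_{loc}$, $p\in L^1_{loc}$ satisfying, in distributions,
$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=f,\qquad \operatorname{div}u=0. \tag{1.1}$$
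It is *suitable* if $u\in L^3_{loc}$, $p\in L^{3/2}_{loc}$, and for all $0\le\psi\in C_c^\infty(\Omega)$,
$$\int|\nabla u|^2\psi\le\int\Big(\tfrac12|u|^2\Delta\psi+\theta\,u\cdot\nabla\psi+f\cdot u\,\psi\Big),\qquad \theta:=\tfrac12|u|^2+p. \tag{1.2}$$
A point is *regular* if $u$ is essentially bounded near it, and *singular* otherwise. Near a regular point, Stokes theory shows that $u$ is $C^1$, and smooth if $f$ is smooth.

We study two questions. Are weak solutions regular? If not, how much integrability makes them regular?

### Previous results

For $n\le4$ all weak solutions are regular (Gerhardt [Ge], Giaquinta–Modica [GM]). For $n\ge5$ the question has been open; see [WY] for a recent account.

* **Criteria.** The best interior Lebesgue criterion we know is due to Frehse and Růžička [FR3]. Weak solutions of the Dirichlet problem are regular if $u\in L^q$ with $q\ge4$ and $q>n/2$. On the torus, their global argument needs only $q\ge4$ and $q>n/4$.
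* **Excluded singularities.** Šverák [Sv] ruled out $(-1)$-homogeneous point singularities. Bang, Gui, Liu, Wang and Xie [BG] ruled out point singularities of size $O(|x|^{-1})$. Gui, Liu, Wang and Xie [GL] ruled out line singularities of size $O(\mathrm{dist}^{-1})$.
* **Irregular solutions.** Luo [Lu] constructed irregular stationary solutions, but in the class $L^2$ rather than $H^1$.
* **Existence.** On $\mathbb R^n$, at least one regular solution exists for each bounded, compactly supported force; see Li–Yang [LY] and Wang–Yang [WY].
* **Partial regularity.** The singular set of a suitable weak solution is $\mathcal H^{n-4}$-null for $n=5$ (Struwe [St], refined in [LYu]) and for $n=6$ (Dong–Strain [DS]).

### New results

**Theorem 1.**

(a) *Let $n\ge5$, $q\ge4$ and $q>(n-1)/2$. A weak solution with $u\in L^q_{loc}(\Omega)$ has no singular points.*

(b) *Let $n\ge8$, write $x=(y,z)\in\mathbb R^{n-1}\times\mathbb R$, and put $\kappa=2(n-5)/(n-1)$. Then*
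$$u=\kappa\,\frac{\big(y,\,-(n-3)z\big)}{|y|^2},\qquad p=\frac{\kappa(n-3)-\kappa^2/2}{|y|^2} \tag{1.3}$$
*is a suitable weak solution in $\mathbb R^n$ with $f=0$ and with equality in (1.2). It is singular on the line $y=0$, and $u\in L^q_{loc}$ for every $q<(n-1)/2$.*

Thus interior regularity fails for all $n\ge8$, and the threshold is $(n-1)/2$ for all $n\ge9$. To our knowledge, (1.3) is the first singular $H^1_{loc}$ solution with a smooth force in any dimension.

Singular sets can be much larger than a line. Put
$$A(x,r)=r^{2-n}\int_{B_r(x)}|u|^2,\qquad E(x,r)=r^{4-n}\int_{B_r(x)}|\nabla u|^2 .$$

**Theorem 2.** *Let $n\ge8$, and let $K\subset\mathbb R^{n-1}$ be nonempty, compact and nowhere dense. In $\Omega=\mathbb R^{n-1}\times(-1,1)$ there is a suitable weak solution with $f\in C^\infty(\overline\Omega)$ whose singular set is exactly $K\times(-1,1)$. Moreover, $u\in H^1\cap L^q$ for all $1\le q<(n-1)/2$, equality holds in (1.2), and $\lim_{r\to0}E(x,r)=0$ at every $x\in\Omega$.*

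The set $K$ may have positive measure. The dimension eight in Theorem 2 is optimal.

**Theorem 3.** *Let $n=7$. There is $\varepsilon_0>0$ such that, for every suitable weak solution, $\limsup_{r\to0}E(x,r)\le\varepsilon_0$ implies that $x$ is regular. The singular set is $\mathcal H^3$-null.*

As a by-product, Theorems 2 and 3 answer Struwe's question [St] on partial regularity in all the remaining dimensions.

**Scope.** We do not decide full regularity for $n=5,6,7$. We also leave open the endpoint $q=(n-1)/2$, and the range $7/2\le q<4$ when $n=8$. Our counterexamples concern interior regularity. Their singular sets reach the boundary, so they do not solve a Dirichlet problem with smooth boundary data.

**Method.** The positive results follow the scheme of Dong and Strain [DS]: test with a regularized fundamental solution, obtain decay of a scale-invariant quantity with some small exponent, and then bootstrap the exponent.

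We apply the Sobolev inequality on spheres rather than balls, which gains one dimension. For scalar equations this device is known; see [FR2, BS, AD]. The use of $\theta$ and of weighted pressure identities is due to Frehse–Růžička [FR1] and Struwe. The counterexamples are thin jets that cross all the relevant spheres, and they show that no further gain is possible.

Throughout, $m=n-1$. "Rescaling" means replacing $(u,p,f)$ by $(ru,r^2p,r^3f)(x+r\,\cdot)$. We write $M$ for the Hardy–Littlewood maximal operator and $Ig=|x|^{1-n}*g$.

## 2. Proof of Theorem 1(b)

Write $\rho=|y|$ and $u=(v,w)$, where
$$v=\kappa y/\rho^2,\qquad w=-\kappa(m-2)z/\rho^2,\qquad \kappa m=2(m-4).$$
First let $\rho>0$. Then $\operatorname{div}_yv=\kappa(m-2)\rho^{-2}=-\partial_zw$.

The field $v$ is a gradient and is independent of $z$. Hence
$$-\Delta v+u\cdot\nabla v=\nabla_y\big(-\operatorname{div}_yv+\tfrac12|v|^2\big)=-\nabla_yp .$$
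Since $\Delta_y\rho^{-2}=-2(m-4)\rho^{-4}$ and $\partial_zp=0$,
$$-\Delta w+v\cdot\nabla_yw+w\,\partial_zw+\partial_zp=\frac w{\rho^2}\big[2(m-4)-2\kappa-\kappa(m-2)\big]=0 .$$
So (1.1) holds off the axis.

On bounded sets,
$$|v|\le C\rho^{-1},\qquad |u|+|p|\le C\rho^{-2},\qquad |\nabla u|\le C\rho^{-3}.$$
As $m\ge7$, we get $\nabla u\in L^2_{loc}$ and $u,p\in L^q_{loc}$ for all $q<m/2$, including $q=3$.

To cross the axis, multiply test functions by a cutoff $\chi(\rho/\epsilon)$ that vanishes for $\rho\le\epsilon$ and equals $1$ for $\rho\ge2\epsilon$. Its gradient is $O(\epsilon^{-1})$, points in the $y$-directions, and is supported in a set of local volume $O(\epsilon^m)$.

The resulting error is $O(\epsilon^{m-3})$ in the definition of the weak gradient of $u$, and $O(\epsilon^{m-5})$ in the momentum equation. In the energy identity
$$|\nabla u|^2=\operatorname{div}\big(\nabla\tfrac12|u|^2-\theta u\big)$$
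the error is $O(\epsilon^{m-6})$, because $|u||\nabla u|+|\theta||v|\le C\rho^{-5}$. All errors tend to zero. ∎

## 3. Any power decay implies regularity

**Lemma 3.1.** *If $B=B_r(x)\Subset\Omega$, then almost everywhere in $B_{r/2}(x)$,*
$$|u|\le C_n\Big(I(|u|^21_B)+r^{-n}\int_B|u|+r^2\|f\|_{L^\infty(B)}\Big).$$

*Proof.* Let $u_1$ be the convolution of the Stokes fundamental solution with $f1_B-\operatorname{div}(u\otimes u\,1_B)$. Then $|u_1|\le CI(|u|^21_B)+Cr^2\|f\|_\infty$.

The difference $u-u_1$ solves the homogeneous Stokes system in $B$, so it is biharmonic. It is therefore bounded on $B_{r/2}(x)$ by $Cr^{-n}\int_B(|u|+|u_1|)$. Finally,
$$r^{-n}\int_B I(|u|^21_B)\le Cr^{1-n}\int_B|u|^2,$$
and the right side is at most $CI(|u|^21_B)$ at every point of $B$. ∎

**Lemma 3.2.** *Suppose that for some $\alpha>0$ we have $A(x,r)\le Cr^\alpha$ for all $x$ near $x_0$ and all small $r$. Then $x_0$ is regular.*

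*Proof.* Let $B$ be a small ball centered at $x_0$ and let $g=|u|^21_B$. Then $\int_{B_r(x)}g\le Cr^{n-2+\alpha}$ for all $x$ and $r$. If $\alpha>1$, summing over dyadic annuli shows that $Ig$ is bounded, and Lemma 3.1 finishes the proof.

If $\alpha<1$, split $g=g_1+g_2$ with $g_1=g1_{B_{2r}(x)}$. Dyadic summation gives $Ig_2\le Cr^{\alpha-1}$ on $B_r(x)$, and also
$$\int(Ig_1)^2=c_n\iint\frac{g_1(\xi)g_1(\xi')}{|\xi-\xi'|^{n-2}}\,d\xi\,d\xi'\le Cr^{n-2+2\alpha}.$$
By Lemma 3.1, the hypothesis now holds with exponent $2\alpha$ in a smaller neighborhood. We may decrease the initial exponent to one of the form $3\cdot2^{-k}$. Finitely many doublings then reach $3/2$. ∎

## 4. Proof of Theorem 1(a)

We work near a fixed point $x_0$. In this section, constants other than $C_n$ may depend on the solution.

The pressure satisfies
$$-\Delta p=\partial_i\partial_j(u_iu_j)-\operatorname{div}f=\operatorname{div}(u\cdot\nabla u-f). \tag{4.1}$$
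Calderón–Zygmund estimates and interior estimates for harmonic functions give $p\in W^{1,4/3}_{loc}$ and, on any rescaled ball,
$$\|p\|_{L^2(B_{1/2})}\le C_n\big(\|u\|_{L^4(B_1)}^2+\|p\|_{L^1(B_1)}+\|f\|_{L^\infty(B_1)}\big). \tag{4.2}$$
Thus $\theta\in L^2_{loc}\cap W^{1,4/3}_{loc}$.

Since $u\otimes u$ and $p$ lie in $L^2_{loc}$, we may test (1.1) with $u\psi$. This gives equality in (1.2). Adding (4.1), we obtain
$$-\Delta\theta+\operatorname{div}(\theta u)=-|\omega|^2+f\cdot u-\operatorname{div}f,\qquad |\omega|^2:=\tfrac12\sum_{i,j}(\partial_iu_j-\partial_ju_i)^2. \tag{4.3}$$

### Step 1. $\theta_+\in L^s_{loc}$ for some $s>n/2$

Let $\beta\in C^2(\mathbb R)$ be convex and vanish on $(-\infty,1]$, with $\beta''$ compactly supported. Let $\zeta\ge0$ be Lipschitz with compact support. Mollify (4.3), discard the term $-|\omega|^2$, and multiply by $\beta'(\theta_\epsilon)\zeta$.

Since $u\in H^1_{loc}$ and $\theta\in L^2_{loc}$, the commutator $u\cdot\nabla\theta_\epsilon-\operatorname{div}(\theta u)_\epsilon$ tends to zero in $L^1_{loc}$ [DL, Lemma II.1]. Young's inequality and Fatou's lemma then give
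$$\tfrac12\int\beta''|\nabla\theta|^2\zeta\le\int(\beta u-\beta'\nabla\theta+\beta'f)\cdot\nabla\zeta+\int\big(\beta'|f||u|+\tfrac12\beta''|f|^2\big)\zeta, \tag{4.4}$$
where $\beta,\beta',\beta''$ are evaluated at $\theta$.

Put $\Theta=\max(\theta,1)$, and let $(P_s)$ be the assertion that $\Theta^{s/2}\in H^1_{loc}$. To prove $(P_t)$ for some $t>1$, we use functions $\beta_k$ as above with $\beta_k''(a)\uparrow a^{t-2}1_{a>1}$. They satisfy $\beta_k^{(i)}(\theta)\le C\Theta^{t-i}$ for $i=0,1,2$, uniformly in $k$.

For $t=3/2$, take $\zeta$ smooth and write $-\int\beta_k'\nabla\theta\cdot\nabla\zeta=\int\beta_k\Delta\zeta$. Since $\Theta^{3/2}(1+|u|)\in L^1_{loc}$, the right side of (4.4) is bounded in $k$. So $(P_{3/2})$ holds.

Because $q>m/2$,
$$\gamma:=\min\Big\{\frac m{m-2}\Big(1-\frac1q\Big),\,1+\frac1n\Big\}>1 .$$
Assume $(P_s)$ with $3/2\le s\le n/2$, and put $t=\gamma s$. We prove $(P_t)$.

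Fix a center. For almost every small $R$, we have $u\in L^q(\partial B_R)$, and both $\Theta^{s/2}$ and its gradient lie in $L^2(\partial B_R)$. The Sobolev inequality on this $m$-dimensional sphere gives $\Theta\in L^{sm/(m-2)}(\partial B_R)$. Since
$$t\le\frac{sm}{m-2}\Big(1-\frac1q\Big)\qquad\text{and}\qquad 2t-s\le\frac{sm}{m-2},$$
Hölder's inequality yields
$$\int_{\partial B_R}\Big(\Theta^t(1+|u|)+\Theta^{t-1}|\nabla\Theta|\Big)<\infty .$$

In (4.4), let $\zeta$ tend to $1_{B_R}$ through radial, piecewise linear functions. For almost every $R$ and all $k$, the first integral on the right converges to a surface integral. By the last display, this surface integral is bounded in $k$.

The second integral on the right is bounded in $k$ as well. Indeed, $\Theta\in L^{sn/(n-2)}_{loc}$ and
$$t-1\le s-\frac12\le s\Big(1-\frac2{(n-1)(n-2)}\Big)\le\frac{sn}{n-2}\Big(1-\frac1q\Big),$$
so $\Theta^{t-1}(1+|u|)\in L^1_{loc}$. Also $\Theta^t\in L^1_{loc}$, since $t\le sn/(n-2)$. Monotone convergence gives $(P_t)$.

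After finitely many steps, $(P_s)$ holds with $s>n/2$.

### Step 2. A weighted estimate

Put
$$D(x,r)=r^{2-n}\int_{B_r(x)}|\theta|,\qquad \alpha=2-n/s>0.$$
Use coordinates $\xi$ centered at $x$. For $0<\tau\le r/2$ let
$$\lambda=(\tau^2+|\xi|^2)^{1/2},\qquad \varphi=-\frac{\lambda^{4-n}}{n-4}.$$
Then $\Delta\varphi=2\lambda^{2-n}+(n-2)\tau^2\lambda^{-n}$, which lies between $2\lambda^{2-n}$ and $n\lambda^{2-n}$. A direct computation gives
$$p\,\Delta\varphi+u_iu_j\partial_{ij}\varphi=\theta\,\Delta\varphi-(n-2)\lambda^{-n}\Big(\tfrac12\tau^2|u|^2+(\xi\cdot u)^2\Big).$$

Test (4.1) with $\chi\varphi$, where $\chi$ is a standard cutoff for $B_{r/2}\subset B_r$. There are three kinds of terms to bound:

* Terms containing derivatives of $\chi$ are at most $C(A+D)(x,r)$.
* The force term is at most $Cr^3$.
* By Step 1 and Hölder's inequality, $\int_{B_r}\theta_+\Delta\varphi\le Cr^\alpha$.

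The remaining terms all have the same sign. Taking the supremum over $\tau$, and separately letting $\tau\to0$, we obtain
$$\sup_{\tau\le r/2}A(x,\tau)+\int_{B_{r/2}}\frac{|\theta(x+\xi)|}{|\xi|^{n-2}}\,d\xi\le C\big(A(x,r)+D(x,r)+r^\alpha\big). \tag{4.5}$$
In particular, $A$ and $D$ are uniformly bounded for centers near $x_0$ and small radii, and $D(x_0,r)\to0$ as $r\to0$.

### Step 3. Further scale-invariant bounds

Put $Q(x,r)=r^{4-n}\int_{B_r(x)}|u|^4$, and rescale $B_r(x)$ to $B_1$. Compare $u$ with its mean on a ball of radius $\rho\le1$ and use the bound on $A$. Almost everywhere in $B_1$, this gives
$$|u|\le C\rho\,M(|\nabla u|1_{B_2})+C/\rho .$$
Optimizing in $\rho$, as in Hedberg [He], we get $|u|^2\le C\big(1+M(|\nabla u|1_{B_2})\big)$. Hence
$$Q(x,r)\le C\big(1+E(x,2r)\big).$$
By (1.2), (4.2) and the bounds on $A$ and $D$,
$$E(x,r/4)\le C\big(1+Q(x,r)^{1/2}\big)\le C+\tfrac12E(x,2r).$$
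Iterating, we find that $E$ and $Q$ are also uniformly bounded.

### Step 4. Smallness

Let $u_r,\theta_r,\omega_r$ be the rescalings at $x_0$. On each fixed ball, $u_r$ is bounded in $H^1\cap L^4$ and $\theta_r$ is bounded in $L^2$ as $r\to0$. Also $\theta_r\to0$ in $L^1_{loc}$, and therefore in $L^{4/3}_{loc}$. Thus $\theta_ru_r\to0$ in $L^1_{loc}$, and (4.3) gives $\omega_r\to0$ in $L^2_{loc}$.

Every subsequential $L^2_{loc}$ limit $U$ of $u_r$ is consequently curl-free and divergence-free, so it is harmonic on $\mathbb R^n$. It satisfies $\int_{B_R}|U|^2\le CR^{n-2}$ for all $R$, so $U=0$. By Rellich's theorem, $A(x_0,r)\to0$.

For $x\in B_r(x_0)$ we have $(A+D)(x,r)\le C_n(A+D)(x_0,2r)$. So (4.5) shows that, for any given $\epsilon>0$, we have $A\le\epsilon$ for all centers sufficiently near $x_0$ and all sufficiently small radii.

### Step 5. Decay

Let $B=B_r(x)$ be a small ball near $x_0$, and let $g=|u|^21_B$. Then $\int_{B_\rho(\xi)}g\le\epsilon\rho^{n-2}$ for all $\xi\in B$ and $\rho>0$. On $B$ it follows that $Ig\le C_n(\rho Mg+\epsilon/\rho)$ for every $\rho$, and so $Ig\le C_n(\epsilon Mg)^{1/2}$.

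Lemma 3.1 and the $L^2$ bound for $M$ now give, for $\tau\le1/2$,
$$Q(x,\tau r)\le C_n(\tau^4+\tau^{4-n}\epsilon^2)\,Q(x,r)+Cr^{12}.$$
Choose $\tau$, and then $\epsilon$, so that the coefficient of $Q(x,r)$ is at most $1/2$. Iteration gives power decay of $Q$, uniformly near $x_0$. Since $A\le C_nQ^{1/2}$, Lemma 3.2 shows that $x_0$ is regular. ∎

## 5. Proof of Theorem 2

Here $m\ge7$. The building block is a fast jet with small energy and small force.

**Proposition 5.1.** *Let $3\le q<m/2$, $0<R\le1$, $k\in\mathbb N$ and $\eta>0$. There is a smooth solution $(u,p,f)$ of (1.1) on $\mathbb R^m\times[-1,1]$, vanishing for $|y|\ge R$, such that*
$$\|f\|_{C^k}+\|u\|_{H^1}+\|u\|_{L^q}+\|p\|_{L^q}\le\eta,\qquad \min_{|z|\le1}|u(0,z)|\ge1/\eta .$$

The jet will have width $\delta\ll1$ and will vary over an axial length $L\gg1$. It therefore suffices to solve the equations to high order in $z/L$, with coefficients that decay away from the axis.

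### 5.1. Function spaces

For $Y\in\mathbb R^m$ let $\langle Y\rangle=(1+|Y|^2)^{1/2}$, and define
$$\|g\|_{l,a}=\sup_Y\ \langle Y\rangle^a\,\big\|g\big(Y+\tfrac12\langle Y\rangle\,\cdot\big)\big\|_{C^{l,1/2}(B_1)} .$$
We call $a$ the weight. Weights add under multiplication, and each derivative raises the weight by one. We use three spaces of radial functions:

* $\mathcal S_a$ consists of those with $\|g\|_{l,a}<\infty$ for all $l$.
* $\mathcal D$ consists of those in $C_c^\infty$.
* $\mathcal X$ is the closure of $\mathcal D$ in $\|\cdot\|_{0,5}$.

By the Arzelà–Ascoli theorem, a set of radial functions that is bounded in $\|\cdot\|_{1,6}$ is a relatively compact subset of $\mathcal X$.

For radial $g$, define
$$Tg(Y)=\int_0^1t^{m-1}g(tY)\,dt,\qquad Jg(Y)=\int_{|Y|}^\infty t\,g(t)\,dt,\qquad Gg=(-\Delta)^{-1}g .$$
Then $Y\,Tg$ is the unique continuous radial vector field with divergence $g$, and $\nabla Jg=-Yg$. Moreover,
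$$\begin{aligned}\|Tg\|_{l,a}&\le C\|g\|_{l,a}&&(0\le a<m),\\ \|Jg\|_{l,a-2}&\le C\|g\|_{l,a}&&(a>2),\\ \|Gg\|_{l+2,3}&\le C\|g\|_{l,5}.\end{aligned} \tag{5.1}$$
The first bound follows from $\|g(t\,\cdot)\|_{l,a}\le Ct^{-a}\|g\|_{l,a}$ for $t\le1$. The second follows from the formulas for $Jg$ and $\nabla Jg$. The third follows from interior Schauder estimates and the inequality $|Y|^{2-m}*\langle Y\rangle^{-5}\le C\langle Y\rangle^{-3}$, which holds because $m>5$.

### 5.2. Reduction to one equation

Let $W(Y,Z)=\sum_{j=0}^NW_j(Y)Z^j$ with $W_j\in\mathcal S_3$, and let $\mu=\delta^2/L^2$. Define
$$S=-TW_Z,\qquad V=YS,\qquad P=-W_Z-\tfrac12|V|^2+J(WS_Z-\mu S_{ZZ}).$$
With $(Y,Z)=(y/\delta,z/L)$, set
$$u=(v,w)=(\delta^{-1}V,\;L\delta^{-2}W),\qquad p=\delta^{-2}P. \tag{5.2}$$
Below, $\Delta$, $\nabla$ and $\operatorname{div}$ applied to capital letters act in $Y$.

Since $\operatorname{div}V=-W_Z$, the field $u$ is divergence-free. Since $V$ is radial, it is a gradient, so $\Delta V=-\nabla W_Z$ and $V\cdot\nabla V=\nabla\frac12|V|^2$. The $y$-component of $-\Delta u+u\cdot\nabla u+\nabla p$ is therefore
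$$\delta^{-3}\big(-\Delta V-\mu V_{ZZ}+V\cdot\nabla V+WV_Z+\nabla P\big)=0 .$$
The $z$-component is
$$L\delta^{-4}\big(\mathcal P(W)+\mu(P_Z-W_{ZZ})\big), \tag{5.3}$$
where
$$\mathcal P(W)=-\Delta W+\mathcal B(W,W_Z),\qquad \mathcal B(a,b)=ab-(Tb)\,Y\cdot\nabla a .$$
This is Prandtl's boundary-layer operator for a round jet. Let $\mathcal P_j$ denote the coefficient of $Z^j$ in $\mathcal P(W)$.

Parametrize $W$ by $g=(g_0,\dots,g_N)\in\mathcal X^{N+1}$, with $W_j=Gg_j$. Then
$$\Pi(g):=(\mathcal P_0,\dots,\mathcal P_N)=g+\mathcal Q(g,g),$$
where $\mathcal Q$ is bilinear and, by (5.1),
$$\|\mathcal Q(g,g')\|_{l+1,6}\le C\|g\|_{l,5}\|g'\|_{l,5}. \tag{5.4}$$
So $\Pi$ is a smooth map of $\mathcal X^{N+1}$ to itself, and its derivative is the identity plus a compact operator.

### 5.3. Decaying profiles of any order

We use two observations.

**(i)** Adding $h(Y)Z^j$ to $W$, with $j\ge1$, leaves $\mathcal P_i$ unchanged for $i<j-1$. It adds $j\mathcal B(W_0,h)$ to $\mathcal P_{j-1}$.

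**(ii)** If $0<W_0\in\mathcal S_3$ and $\phi\in\mathcal D$, then the equation $\mathcal B(W_0,h)=\phi$ has a solution $h\in G(\mathcal S_6)$.

The first is immediate from the definition of $\mathcal P$. For the second, take $b=W_0\,Y\,T(\phi/W_0^2)$ and $h=\operatorname{div}b$. Then $Y\,Th=b$, and so
$$\mathcal B(W_0,h)=W_0^2\operatorname{div}(b/W_0)=\phi .$$
Also $h=\phi/W_0+T(\phi/W_0^2)\,Y\cdot\nabla W_0\in\mathcal S_4$. Hence $-\Delta h\in\mathcal S_6$, and $h=G(-\Delta h)$ by Liouville's theorem.

**Lemma 5.2.** *Let $g^*\in(\mathcal X\cap\mathcal S_5)^{N+1}$ with $Gg_0^*>0$. There is a finite-dimensional space $F\subset\mathcal D$ with the following property. Let $\mathcal E$ map the unit ball about $g^*$ into $\mathcal X^{N+1}$, with sufficiently small $C^1$ norm. Then the equation*
$$\Pi(g)+\mathcal E(g)=\Pi(g^*)+(0,\dots,0,\phi)$$
*has a solution $(g,\phi)\in\mathcal X^{N+1}\times F$ with $\|g-g^*\|+\|\phi\|\le C\|\mathcal E\|_{C^0}$.*

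*Proof.* The range of $\Pi'(g^*)$ is closed and has finite codimension. Suppose that a continuous functional $(\ell_0,\dots,\ell_N)$ annihilates both this range and $\{0\}^N\times\mathcal D$. Then $\ell_N=0$, because $\mathcal D$ is dense in $\mathcal X$.

Suppose next that $\ell_j=\dots=\ell_N=0$ for some $j\ge1$. Vary $W_j$ in the direction $h$ given by (ii). By (i), $\ell_{j-1}(\phi)=0$ for every $\phi\in\mathcal D$, so $\ell_{j-1}=0$. By downward induction, the functional is zero.

It follows that for some finite-dimensional $F\subset\mathcal D$, the Fredholm operator
$$(g,\phi)\mapsto\Pi'(g^*)g-(0,\dots,0,\phi)$$
maps $\mathcal X^{N+1}\times F$ onto $\mathcal X^{N+1}$. It has a bounded right inverse, and the contraction mapping theorem gives the result. ∎

**Lemma 5.3.** *For every $N\ge0$ there is $g\in(\mathcal X\cap\mathcal S_5)^{N+1}$ with $W_0>0$ and $\Pi(g)\in\{0\}^N\times\mathcal D$.*

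*Proof.* For $N=0$, take any nonzero $g_0\in\mathcal D$ with $g_0\ge0$.

Let $N\ge1$ and start from a solution for $N-1$. By (i) and (ii), we can append a coefficient $W_N$ so that $\mathcal P_0=\dots=\mathcal P_{N-1}=0$. Call the resulting vector $g^*$.

Choose $\phi_*\in\mathcal D$ close to $\mathcal P_N(g^*)$ in $\mathcal X$. Apply Lemma 5.2 with the constant map $\mathcal E=(0,\dots,0,\mathcal P_N(g^*)-\phi_*)$. We obtain $g$, as close to $g^*$ as we wish, with
$$\Pi(g)=(0,\dots,0,\phi_*+\phi).$$
The identity $g=\Pi(g)-\mathcal Q(g,g)$, together with (5.4) and induction on $l$, shows that each $g_j$ lies in $\mathcal S_5$.

It remains to check that $W_0>0$. The equation $\mathcal P_0=0$ reads $\mathcal LW_0=0$, where
$$\mathcal L=-\Delta-(TW_1)\,Y\cdot\nabla+W_1 .$$
There is $R_0$, uniform for $g$ near $g^*$, such that
$$\mathcal L|Y|^{-1}=(m-3)|Y|^{-3}+O(|Y|^{-4})>0\qquad\text{for }|Y|\ge R_0 .$$
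If $g$ is close enough to $g^*$, then $W_0>0$ on $|Y|\le R_0$. Outside this ball, $|Y|W_0$ solves an elliptic equation with a positive zeroth-order coefficient, and it tends to zero at infinity. The weak and strong maximum principles show that it is positive. ∎

### 5.4. Proof of Proposition 5.1

Choose $\sigma\in(0,1/4)$ with $q(2+2\sigma)<m$. Then choose $N$ with $\sigma(N-1)>k+4$. Let $g^*$ be given by Lemma 5.3, and put $L=\delta^{-\sigma}$. We will let $\delta\to0$. All constants are independent of $\delta$.

**Correcting the profile.** Let $\chi\in\mathcal D$ equal $1$ on the unit ball. Let $\mathcal E_\delta(g)$ consist of the coefficients of $Z^0,\dots,Z^N$ in
$$\mu\,\chi(\delta Y)\,(P_Z-W_{ZZ}).$$
By (5.1), every term of $P_Z-W_{ZZ}$ has weight at least $3$, except $\mu JS_{ZZZ}$, which has weight $1$. For $a\le5$,
$$\|\chi(\delta\,\cdot)h\|_{l,5}\le C\delta^{a-5}\|h\|_{l,a}.$$
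Since $\mu\delta^{-2}=L^{-2}$ and $\mu^2\delta^{-4}=L^{-4}$, we get
$$\|\mathcal E_\delta(g)\|_{l+2,5}\le C_lL^{-2}\big(1+\|g\|_{l,5}^2\big). \tag{5.5}$$

The map $\mathcal E_\delta$ is a polynomial of degree two with values in $\mathcal X^{N+1}$. Its $C^1$ norm on bounded sets is therefore $O(L^{-2})$. Lemma 5.2 gives solutions $g^\delta\to g^*$. By their equation, (5.4), (5.5) and induction on $l$, they are bounded in every norm $\|\cdot\|_{l,5}$, uniformly in $\delta$.

**The force.** Define $(u,p)$ from $g^\delta$ by (5.2). For $|y|\le1$, the bracket in (5.3) is a polynomial in $Z$ that is divisible by $Z^N$. Its coefficients are bounded in $C^k$, uniformly in $\delta$. Hence on $\{|y|\le1,\ |z|\le1\}$ the force has $C^k$ norm at most
$$C\delta^{-4-k}L^{1-N}\longrightarrow0 .$$

**The size of the solution.** Put $d=\delta+|y|$. On the same set,
$$|u|+|p|\le CL\delta\,d^{-3}\le C\delta^\sigma|y|^{-2-2\sigma},\qquad |\nabla u|\le CL\delta\,d^{-4}\le C\delta^\sigma|y|^{-3-2\sigma}.$$
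Since $q(2+2\sigma)<m$ and $6+4\sigma<m$, the required norms of $u$ and $p$ tend to zero. On the axis,
$$w(0,z)=L\delta^{-2}\big(Gg_0^*(0)+o(1)\big)\longrightarrow\infty,$$
uniformly for $|z|\le1$.

**Cutting off.** The field $a=y\,Tw$ satisfies $u=(-\partial_za,\operatorname{div}_ya)$. Take $\zeta\in C_c^\infty(\{|y|<R\})$ with $\zeta=1$ for $|y|\le R/2$. Replace $u$ and $p$ by
$$\big(-\partial_z(\zeta a),\ \operatorname{div}_y(\zeta a)\big)\qquad\text{and}\qquad\zeta p,$$
and define $f$ by (1.1). The new velocity is divergence-free, and nothing changes for $|y|\le R/2$.

On $R/2\le|y|\le R$, the functions $a$ and $p$ and each of their derivatives are $O(L\delta)=o(1)$. So all the required bounds hold when $\delta$ is small. ∎

### 5.5. Superposition

Since $K$ is nowhere dense, there are distinct points $y_j\notin K$ with $\operatorname{dist}(y_j,K)\to0$ whose set of accumulation points is $K$. Let
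$$R_j=\min\Big\{1,\ \tfrac13\operatorname{dist}\big(y_j,\;K\cup\{y_i:i\ne j\}\big)\Big\}.$$
The closed balls $\overline B_{R_j}(y_j)$ are disjoint, and they form a locally finite family outside $K$.

Choose $3\le q_j\uparrow m/2$ and put $\eta_j=2^{-j}R_j^n$. Let $(u_j,p_j,f_j)$ be the jet of Proposition 5.1 with parameters $(q_j,R_j,j,\eta_j)$, translated so that its axis is $y=y_j$. Set
$$(u,p,f)=\sum_j(u_j,p_j,f_j).$$

The supports are disjoint, so the partial sums are smooth solutions and satisfy (1.2) with equality. The velocities converge in $H^1$. The velocities and pressures converge in $L^q$ for all $1\le q<m/2$, including $q=3$. The forces converge in every $C^k$. Hence the limit solves (1.1) and satisfies (1.2) with equality.

Outside $K\times(-1,1)$ the sum is locally finite, hence smooth. Every neighborhood of a point $x\in K\times(-1,1)$ meets infinitely many axes. Since $u$ is continuous near the $j$-th axis and $|u|\ge2^j$ on it, $x$ is singular.

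Finally, for such $x$, the ball $B_r(x)$ meets the $j$-th tube only if $R_j\le r$. Therefore
$$\int_{B_r(x)}|\nabla u|^2\le\sum_{R_j\le r}\eta_j^2\le r^{2n},$$
and $E(x,r)\to0$. At all other points this limit follows from smoothness. ∎

## 6. Proof of Theorem 3

Let $n=7$, and put
$$\Phi(x,r)=A(x,r)+E(x,r)+r^6\|f\|^2_{L^\infty(B_r(x))}.$$

**Lemma 6.1.** *If $B_r(x)\Subset\Omega$, $\Phi(x,r)\le1$ and $0<\tau\le1/8$, then*
$$\Phi(x,\tau r)\le C\tau^{1/4}\Phi(x,r)+C_\tau\Phi(x,r)^{5/4},$$
*where $C$ is absolute and $C_\tau$ depends only on $\tau$.*

*Proof.* Rescale to $x=0$ and $r=1$, and write $\Phi=\Phi(0,1)$.

**The pressure.** Let $\tilde u$ be $u$ times a cutoff for $B_{3/4}\subset B_1$, and let
$$g=\sum_{i,j}\big(\partial_i\tilde u_j\,\partial_j\tilde u_i-\partial_i\tilde u_i\,\partial_j\tilde u_j\big).$$
By [CLMS], for $a,b\in H^1(\mathbb R^n)$ the Jacobian $\partial_ia\,\partial_jb-\partial_ja\,\partial_ib$ lies in the Hardy space, with norm at most $C\|\nabla a\|_2\|\nabla b\|_2$. Riesz transforms are bounded on that space. Hence $p_1=(-\Delta)^{-1}g$ satisfies
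$$\|p_1\|_{W^{2,1}(B_1)}\le C\Phi .$$
The function $p_2=-(-\Delta)^{-1}\operatorname{div}(f1_{B_1})$ has $C^{0,3/4}(B_1)$ norm at most $C\Phi^{1/2}$.

By (4.1), $p_3=p-p_1-p_2$ is harmonic in $B_{3/4}$. Its gradient is
$$\nabla p_3=\Delta u-\operatorname{div}(u\otimes u)+f-\nabla p_1-\nabla p_2 .$$
Averaging this identity against a smooth radial bump gives $|\nabla p_3|\le C\Phi^{1/2}$ in $B_{1/2}$. Subtracting a constant from $p$ does not affect (1.2), so we may assume that
$$p=p_1+h,\qquad |h(x)|\le C\Phi^{1/2}|x|^{3/4}\quad\text{in }B_{1/2}.$$

**The flux through spheres.** For $R<1/2$ define
$$e(R)=\Phi+\int_{\partial B_R}\Big(|\nabla u|^2+\frac{|u|^2}{R^2}+|\nabla^2p_1|+\frac{|\nabla p_1|}R+\frac{|p_1|}{R^2}\Big),$$
$$\mathcal N(R)=\int_{B_R}\big(|\nabla u|^2-f\cdot u\big)-\int_{\partial B_R}\big(u\cdot\partial_\nu u-h\,u\cdot\nu\big).$$
Hardy's inequalities in $L^2$ and $L^1$ give $\int_0^{1/2}e(R)\,dR\le C\Phi$.

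On a six-dimensional sphere, the embeddings $H^1\subset L^3$ and $W^{2,1}\subset L^{3/2}$ hold and are scale invariant. So for almost every $R$,
$$\|u\|_{L^3(\partial B_R)}^2+\|p_1\|_{L^{3/2}(\partial B_R)}\le Ce(R).$$
In (1.2), integrate the Laplacian term by parts once and let $\psi\to1_{B_R}$ radially. For almost every $R$ this gives
$$\mathcal N(R)\le-\int_{\partial B_R}\big(\tfrac12|u|^2+p_1\big)u\cdot\nu\le Ce(R)^{3/2}.$$

The right side need not be integrable in $R$, so we need a second bound. The trace inequality gives $\|u\|_{L^2(\partial B_R)}\le C\Phi^{1/2}$, uniformly in $R$. The definition of $\mathcal N$ then yields $\mathcal N(R)\le C\Phi^{1/2}e(R)^{1/2}$. Taking the geometric mean of the two bounds, we obtain
$$\mathcal N(R)\le C\Phi^{1/4}e(R). \tag{6.1}$$

**The Dong–Strain test function.** Let $\lambda=(\tau^2+|x|^2)^{1/2}$ and $\psi=\chi\lambda^{-5}$, where $\chi$ is a radial, nonincreasing cutoff for $B_{1/4}\subset B_{1/2}$. Multiply (6.1) by $-\psi'(R)\ge0$ and integrate in $R$:
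$$\int\Big(|\nabla u|^2\psi-\tfrac12|u|^2\Delta\psi\Big)\le\int\big(h\,u\cdot\nabla\psi+f\cdot u\,\psi\big)+C_\tau\Phi^{5/4}.$$

Since $-\Delta\lambda^{-5}=35\tau^2\lambda^{-9}$, the left side is at least
$$c\,\tau^{-2}(A+E)(0,\tau)-C\Phi .$$
The integral on the right is at most
$$C\Phi^{1/2}\int_{B_{1/2}}|u|\,\lambda^{-21/4}\le C\tau^{-7/4}\Phi .$$
Multiply by $\tau^2$. The force term in $\Phi(0,\tau)$ is at most $\tau^6\Phi$, so the lemma follows. ∎

We now finish the proof of Theorem 3. Fix $\tau$ with $C\tau^{1/4}\le1/4$, and then $\varepsilon_1\le1$ with $C_\tau\varepsilon_1^{1/4}\le1/4$. Whenever $\Phi(x,r)\le\varepsilon_1$, the lemma gives $\Phi(x,\tau r)\le\frac12\Phi(x,r)$.

Suppose $\Phi(x_0,r)\le2^{-5}\varepsilon_1$ for a single radius $r$. Then $\Phi(x,r/2)\le\varepsilon_1$ for all $x\in B_{r/2}(x_0)$. Iteration gives uniform power decay of $A$ near $x_0$, so $x_0$ is regular by Lemma 3.2.

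Poincaré's inequality gives
$$A(x_0,r/2)\le\tfrac12A(x_0,r)+CE(x_0,r).$$
Hence $\limsup_{r\to0}\Phi(x_0,r)\le C\limsup_{r\to0}E(x_0,r)$. This proves the criterion for a sufficiently small $\varepsilon_0$.

Finally, since $|\nabla u|^2\in L^1_{loc}$, the set where $\limsup_{r\to0}r^{-3}\int_{B_r(x)}|\nabla u|^2>0$ is $\mathcal H^3$-null [EG, §2.4.3]. This set contains the singular set. ∎
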